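\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\ii}{\mathrm i}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Berry--Esseen bounds from correlation decay alone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a multivariate Berry--Esseen theorem, over all convex sets, for bounded observables of a measure-preserving transformation that satisfy a functional correlation bound with any summable rate. The error is $O(N^{-1/2})$ when the rate has a finite first moment, and our estimate is sharp for every summable power rate. In dimension one we also obtain $O(N^{-1/2})$ from a weaker condition on products, with a faster rate of decay. In particular, the Berry--Esseen theorem holds without a logarithmic loss for bounded stationary sequences that are strongly mixing at an exponential rate. The proofs combine Stein's method with an average of the test function along the orbit. An example shows that the results fail without invariance of the measure.
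\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Consider a transformation $T$ preserving a probability measure $\mu$ on a space $X$, and a bounded measurable observable $f:X\to\bR^d$ of mean zero. We ask which information on the decay of correlations makes the law of
\[
W=W(N)=\frac1{\sqrt N}\sum_{j=0}^{N-1}f\circ T^j
\]
as close to a normal law as it would be for independent summands. Closeness will be measured uniformly over convex sets. For $d=1$ this is the Kolmogorov distance, up to a factor of two.

Hella, Lepp\"anen and Stenlund \cite{HLS} adapted Stein's method \cite{Stein} to this setting. For test functions with three bounded derivatives their theorem gives the rate $N^{-1/2}\log N$ if correlations decay exponentially, and $N^{-1/2+1/(\gamma+1)}$ if they decay like $n^{-\gamma}$, $\gamma>2$. Their hypotheses are now usually derived from a \emph{functional correlation bound} \cite{L17,LS17}, and this bound has become a standard assumption in the subject. With enough decay it yields the rate $N^{-1/2}$ for smooth test functions \cite{LS20}, for Lipschitz test functions by a theorem of P\`ene \cite{Pene}, and, when $d=1$, in the quadratic Wasserstein distance, by recent work of Hafouta and Lepp\"anen \cite{HL}. None of these results gives that rate for indicator functions.

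For indicators, the optimal bounds known to us rely on more structure. Gou\"ezel \cite{Gou05} treated expanding Young towers for $d=1$, and Lepp\"anen \cite{L24} treated convex sets for compositions of uniformly expanding full-branch maps. In probability theory the rate $N^{-1/2}$ is known for Harris recurrent Markov chains \cite{Bol82}, under uniform mixing \cite{Rio96} (see also \cite{WH}), and for functions of independent variables \cite{J16,J26}. For general strongly mixing sequences, Tikhomirov's bound \cite{Tik} contains a logarithm even when the mixing rate is exponential. Whether it can be removed is recorded as an open problem in \cite{LahSun}.

We show that the functional correlation bound alone gives the optimal estimate over convex sets, in every dimension and for the whole range of summable rates. We also remove Tikhomirov's logarithm for bounded variables.

The difficulty is the following. Treating two pieces of a trajectory as independent causes an error which depends on the gap between them but does not decrease with $N$. To reach $N^{-1/2}$, one needs to know that this error matters only when the sum is near the boundary of the test set. A correlation bound gives no such conditional information, and we get it from invariance. All the sums $W\circ T^j$ have the same law, so a test function may be replaced by its average along these sums. If the function is concentrated near the boundary of a convex set, the average is a normalized occupation time of a walk, and it is typically of order $N^{-1/2}$. Applying the correlation bound to the average, rather than to the function itself, gains exactly this factor.

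Averaging over shifts is of course the idea of van der Corput's inequality, but we have not seen it used in this way. The other tools are familiar. The telescoping in Proposition~\ref{prop:smooth} follows Sunklodas \cite{Sun} and \cite{LS20}. The alternation of long and short blocks goes back to Bernstein, products of differences appear in \cite{Tik}, and the induction on $N$ is in the manner of \cite{Bol84,Gotze}.

\smallskip
\noindent{\bf Notations and conventions.}
We write $f^j=f\circ T^j$, $S_I=\sum_{j\in I}f^j$ and $S_n=S_{[0,n)}$. Intervals of indices consist of integers. The symbols $\bE$ and $\bP$ refer to $\mu$ and to any independent auxiliary variables. If $F$ is a function of finitely many variables, each ranging over the ball $\{|x|\le\|f\|_\infty\}\subset\bR^d$, then $\|F\|_*$ is $\sup|F|$ plus the largest of the Lipschitz constants of $F$ in a single variable. The norm $\|D^jh\|_\infty$ is the largest supremum of a partial derivative of order~$j$. Convex sets are assumed to be Borel.

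\smallskip
\noindent{\bf Structure of the paper.}
The results are stated in Section~\ref{sec:results}. Section~\ref{sec:review} recalls Stein's equation and sets up a decomposition of an indicator into scales. Section~\ref{sec:prelim} contains three preliminary estimates, and Section~\ref{sec:proofs} proves the main theorems. In Section~\ref{sec:applications} we verify the assumptions for billiards and Young towers, and give the examples on sharpness.

\section{Main results}\label{sec:results}

Whenever the series converges, let
\[
\Sigma=\bE(f\otimes f)+\sum_{n\ge1}\bE(f^n\otimes f+f\otimes f^n).
\]
Let $\mu_n$ be the law of $S_n$, let $\Phi_t=\cN(0,t\Sigma)$ for $t>0$, and put $\nu_n=\mu_n-\Phi_n$. The quantity to be estimated is
\[
\delta_N=\sup_{U\text{ convex}}|\nu_N(U)|=\sup_{U\text{ convex}}\bigl|\bP(W\in U)-\cN(0,\Sigma)(U)\bigr|.
\]

\subsection{Discrete time: multivariate case}

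\begin{thm}\label{thm:main}
Let $f:X\to\bR^d$ be bounded and measurable, with $\mu(f)=0$. Assume:
\begin{itemize}
\item[\bf(A1)] There is a non-increasing summable sequence $(\rho(n))_{n\ge0}$, with $\rho(0)\ge1$, such that
\[
\left|\int G(x,x)\,d\mu(x)-\iint G(x,y)\,d\mu(x)\,d\mu(y)\right|\le\|F\|_*\,\rho(b-a)
\]
whenever $0\le a<b\le c$ and $G(x,y)=F(f^0(x),\dots,f^a(x),f^b(y),\dots,f^c(y))$.
\item[\bf(A2)] The matrix $\Sigma$, which exists by \textup{(A1)}, is positive definite.
\end{itemize}
Then, for all $N\ge1$,
\begin{equation}\label{eq:main}
\delta_N\le C\omega_N,\qquad\text{where}\quad
\omega_N=\sum_{n\ge0}\min\Bigl\{1,\frac{n+1}{\sqrt N}\Bigr\}\rho(n).
\end{equation}
The constant $C$ depends only on $d$, $\|f\|_\infty$, $\sum_n\rho(n)$ and the least eigenvalue of $\Sigma$.
\end{thm}

Thus $\delta_N=O(N^{-1/2})$ as soon as $\sum_n n\rho(n)<\infty$. For $\rho(n)=O(n^{-\gamma})$ we get
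\begin{equation}\label{eq:rates}
\delta_N=
\begin{cases}
O(N^{-1/2}),&\gamma>2,\\
O(N^{-1/2}\log N),&\gamma=2,\\
O(N^{-(\gamma-1)/2}),&1<\gamma<2.
\end{cases}
\end{equation}

Assumption (A1) is the functional correlation bound, in the form used in \cite{HL}. It is formally stronger than the correlation conditions of \cite{HLS}, which involve one fixed test function, but it holds in the examples of that paper. Unlike \cite{HLS}, we do not track the dependence of $C$ on $d$.

\subsection{Discrete time: univariate case}
Assumption (A1) allows arbitrary functions of the past and the future jointly. For $d=1$, products of exponentials suffice if the decay is fast enough. The condition below resembles the one introduced in \cite{Gou10}.

\begin{thm}\label{thm:1d}
Let $f:X\to\bR$ be bounded and measurable, with $\mu(f)=0$. Assume:
\begin{itemize}
\item[\bf(B1)] There is $C_0\ge1$ such that
\[
|\bE(H_1H_2)-\bE H_1\,\bE H_2|\le C_0\bigl(1+\max_j|t_j|\bigr)(b-a)^{-200}
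\]
whenever $0\le a<b\le c$, $t_j\in\bR$, $H_1=\exp(\ii\sum_{j=0}^at_jf^j)$ and $H_2=\exp(\ii\sum_{j=b}^ct_jf^j)$.
\item[\bf(B2)] The number $\sigma^2=\Sigma$, which exists by \textup{(B1)}, is positive.
\end{itemize}
Then $\delta_N\le CN^{-1/2}$ for all $N\ge1$, where $C$ depends only on $C_0$, $\|f\|_\infty$ and $\sigma$.
\end{thm}

Let $\alpha(n)$ and $\beta(n)$ denote the coefficients of strong mixing and of absolute regularity of a sequence. By their definitions, (A1) holds with $\rho=2\beta$ if $\beta$ is summable, and the left side in (B1) is at most $16\alpha(b-a)$. Hence:

\begin{cor}\label{cor:mixing}
For a bounded, centered, strictly stationary sequence in $\bR^d$ with $\Sigma$ positive definite, $\delta_N=O(N^{-1/2})$ in each of the following cases:
\begin{itemize}
\item[(i)] $\sum_n n\beta(n)<\infty$;
\item[(ii)] $d=1$ and $\alpha(n)=O(n^{-200})$.
\end{itemize}
\end{cor}

The exponent $200$ has not been optimized. We do not know whether $\sum_n n\alpha(n)<\infty$ is enough in (ii).

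\subsection{Continuous time}
Let $(T^t)_{t\ge0}$ be a measurable semiflow preserving $\mu$, let $f$ be bounded and centered, and put $V(t)=t^{-1/2}\int_0^tf\circ T^s\,ds$.

\begin{cor}
If $T^1$ and the observable $\int_0^1f\circ T^s\,ds$ satisfy \textup{(A1)} and \textup{(A2)}, then
\[
\sup_{U\textup{ convex}}|\bP(V(t)\in U)-\cN(0,\Sigma)(U)|\le C\omega_{\lfloor t\rfloor},\qquad t\ge1.
\]
\end{cor}

\begin{proof}
As noted in \cite{HLS}, $V(t)$ differs by at most $2\|f\|_\infty t^{-1/2}$ from the sum $W(\lfloor t\rfloor)$ of the time-one map. Apply Theorem~\ref{thm:main} to the outer and inner parallel sets of $U$, and use \eqref{eq:shell} below.
\end{proof}

\subsection{Sharpness}
The rates \eqref{eq:rates} cannot be improved, and invariance cannot be dropped.

\begin{prop}\label{prop:sharp}
Let $\gamma>1$ and $d=1$.
\begin{itemize}
\item[(i)] There is a system satisfying \textup{(A1)} with $\rho(n)=C(n+1)^{-\gamma}$, and \textup{(A2)}, for which $\limsup_N\delta_N/\omega_N>0$.
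\item[(ii)] There is a non-stationary sequence of centered $\pm1$-valued variables with $\beta(n)=O(n^{-\gamma})$, whose partial sums satisfy $\operatorname{Var}S_N=N+O(1)$, such that the Kolmogorov distance between $S_N/\sqrt N$ and $\cN(0,1)$ is at least $cN^{-\gamma/(2\gamma+1)}$ for some $c>0$ and infinitely many $N$.
\end{itemize}
\end{prop}

Part (ii) shows that no polynomial rate in (A1) or (B1) gives $N^{-1/2}$ for non-stationary sequences. This contrasts with the results of \cite{LS20,HL} for smoother metrics.

\section{Review of Stein's method and smoothing}\label{sec:review}

In this section we use only that $\Sigma$ is positive definite. From now on, $C$ and $c$ are positive constants with the dependence allowed in the theorem being proved.

\subsection{The Stein equation}
We need the following standard fact; see \cite{Gotze} and \cite[Lemma~3.3]{HLS}.

\begin{lem}\label{lem:stein}
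If $h$ is smooth with bounded derivatives of orders $1,2,3$, then
\[
n\tr\Sigma D^2A(y)-y\cdot\nabla A(y)=h(y)-\Phi_n(h)
\]
has a solution $A\in C^3(\bR^d)$ with $\|D^jA\|_\infty\le\|D^jh\|_\infty$ for $j=1,2,3$.
\end{lem}

\subsection{Convex sets}
For convex $U$ and $t>0$, the sets $U^t=\{y:\dist(y,U)\le t\}$ and $U^{-t}=\{y:\dist(y,U^c)>t\}$ are convex. Their difference is the $t$-neighborhood of $\partial U$. By \cite[Section~3]{BR},
\begin{equation}\label{eq:shell}
\Phi_n(U^t\setminus U^{-t})\le Ct/\sqrt n .
\end{equation}
The cases $U=\emptyset,\bR^d$ are trivial throughout. Otherwise define
\[
u_r(y)=\bigl(1+\dist(y,\partial U)/r\bigr)^{-2}=\int_0^\infty1_{U^{rt}\setminus U^{-rt}}(y)\,\frac{2\,dt}{(1+t)^3}.
\]
This function increases with $r$, and
\begin{equation}\label{eq:u}
|\nabla u_r|\le\frac{2u_r}r\ \text{ a.e.},\qquad
u_r(y+x)\ge\frac{u_r(y)}{(1+|x|/r)^2},\qquad
\int_{|y-x|\le t}u_r(y)\,dy\le Crt^{d-1}.
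\end{equation}
The last bound follows from \eqref{eq:shell} by translation and scaling, because a Gaussian density is bounded below on a ball.

\subsection{Decomposition into scales}
For a kernel $k$ on $\bR^d$, write $k_\ell(x)=\ell^{-d}k(x/\ell)$. Fix even real Schwartz functions $\phi$ and $p$ with the following properties. The function $\phi$ is a probability density, and $\hat\phi$ is supported in $\{|t|\le1\}$. The function $\hat p$ takes values in $[0,1]$, equals $1$ on $\{|t|\le1\}$, and vanishes for $|t|\ge2$. Choose $a_0$ with $\int_{|x|\le a_0}\phi=\frac34$, and put
\[
\psi=p-p_2,\qquad\tilde\psi=p_{1/2}-p_4 .
\]
Then $\hat\psi$ is supported in $\{\frac12\le|t|\le2\}$, and $p*\phi=\phi$, $\tilde\psi*\psi=\psi$, $\int\tilde\psi=0$. If $L/r$ is a power of two, then
\begin{equation}\label{eq:LP}
p_r=p_L+\sum_{r\le\ell<L}\psi_\ell ,
\end{equation}
where such sums always run over $\ell=r,2r,4r,\dots$. Since $\tilde\psi$ has integral zero and decays rapidly,
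\begin{equation}\label{eq:psi}
\|\Phi_t*\tilde\psi_\ell\|_1\le C\ell/\sqrt t,\qquad
|\tilde\psi_\ell*1_U|+|\nabla(\tilde\psi_\ell*1_U)|\le Cu_\ell\quad(\ell\ge1).
\end{equation}

The next lemma is a version of the classical smoothing inequality \cite[Section~11]{BR}.

\begin{lem}\label{lem:smoothing}
If $L=2^i\ell_1$ with an integer $i\ge0$, then
\[
\delta_N\le C\frac{\ell_1}{\sqrt N}+C\Bigl(\frac L{\sqrt N}\Bigr)^6
+2\sup_U\Bigl(|\nu_N(p_L*1_U)|+\sum_{\ell_1\le\ell<L}|\mu_N(\psi_\ell*1_U)|\Bigr).
\]
\end{lem}

\begin{proof}
Let $t=a_0\ell_1$ and $\delta'=\sup_U|\nu_N(\phi_{\ell_1}*1_U)|$. For $|x|\le t$ we have $U\subset U^t+x\subset U^{2t}$, so $\nu_N(U^t+x)\ge\nu_N(U)-C\ell_1/\sqrt N$. Integrating over all $x$ against $\phi_{\ell_1}$ gives
\[
\delta'\ge\tfrac34\nu_N(U)-\tfrac14\delta_N-C\ell_1/\sqrt N .
\]
Using $U^{-t}$ gives the same inequality with $-\nu_N(U)$. Hence $\delta_N\le2\delta'+C\ell_1/\sqrt N$.

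Since $\phi=p*\phi$ and translates of convex sets are convex, $\delta'\le\sup_U|\nu_N(p_{\ell_1}*1_U)|$. Now apply \eqref{eq:LP}, and note that
\[
|\Phi_N(\psi_\ell*1_U)|\le\|\psi\|_1\|\Phi_{N/6}*\tilde\psi_\ell\|_1^6\le C(\ell/\sqrt N)^6 .\qedhere
\]
\end{proof}

\section{Preliminary results}\label{sec:prelim}

Assume (A1) and (A2). Put
\[
B_n=\sqrt n\,\omega_n=\sum_{i\ge0}\min\{i+1,\sqrt n\}\rho(i),
\]
so that $B_n\ge1$ and $B_n$ is non-decreasing. Fix $N$, and abbreviate $B=B_N$ and $\omega=\omega_N$. As $\delta_N\le1$, we may and do assume that $\omega$ is below a small constant; then $N\ge\omega^{-2}$ is large. For $1\le n\le N$, monotonicity of $\rho$ gives $B\ge\rho(n)\sum_{i=1}^n\sqrt i$, whence
\begin{equation}\label{eq:rho}
\rho(n)\le CBn^{-3/2},\qquad1\le n\le N .
\end{equation}
Also $|\bE(f\otimes f^n)|\le C\rho(n)$, which implies
\begin{equation}\label{eq:var}
\bE|S_n|^2\le Cn,\qquad|\bE(S_n\otimes S_n)-n\Sigma|\le C\sum_i\min\{i,n\}\rho(i)\le C\sqrt n\,B_n .
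\end{equation}
We write $\Delta_vh(y)=h(y+v)-h(y)$.

\begin{lem}[Decoupling]\label{lem:dec}
Let $F$ be a function of $(f^j)_{j\in J\cup J'}$, where $J$ and $J'$ are finite and $J$ lies in an interval at distance at least $g\ge1$ from $J'$. Replacing $(f^j)_{j\in J}$ by an independent copy changes $\bE F$ by at most $3\|F\|_*\rho(g)$.
\end{lem}

\begin{proof}
Divide $J'$ into its parts to the left and to the right of $J$. Two applications of (A1) make the three groups independent, and a third one rejoins the two parts of $J'$. Integrating out a group of variables does not increase $\|F\|_*$.
\end{proof}

\subsection{Smooth test functions}

\begin{prop}\label{prop:smooth}
For $h$ as in Lemma~\ref{lem:stein} and all $n\ge1$,
\[
|\nu_n(h)|\le C\omega_n\bigl(n\|D^2h\|_\infty+n^{3/2}\|D^3h\|_\infty\bigr).
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:stein} with $V=\nabla A$, it suffices to show the following. If $V:\bR^d\to\bR^d$ satisfies $\|DV\|_\infty\le a_1$ and $\|D^2V\|_\infty\le a_2$, and $\bar D=\bE\,DV(S_n)$, then
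\begin{equation}\label{eq:steinest}
|\bE[S_n\cdot V(S_n)]-n\tr\Sigma\bar D|\le CB_n(\sqrt n\,a_1+na_2).
\end{equation}

Fix $j\in[0,n)$. Let $\eta_k$ be the sum of the $f^i$ with $i\in[0,n)$ and $|i-j|=k$, and let $R_k=\sum_{l\ge k}\eta_l$. Thus $R_0=S_n$ and $R_n=0$. Since $\bE f^j=0$,
\[
\bE[f^j\cdot V(S_n)]-\bE[f^j\cdot\bar DS_n]=\sum_{k=0}^{n-1}e_k,\qquad
e_k=\bE\bigl[f^j\cdot(V(R_k)-V(R_{k+1})-\bar D\eta_k)\bigr].
\]
The function in parentheses has $\|\cdot\|_*\le Ca_1$. Decoupling $f^j$ gives $|e_k|\le Ca_1\rho(k)$; for $k=0$ this is trivial.

For a second bound, put $D_l=DV(R_l)-DV(R_{l+1})$ and write the function in parentheses as
\[
\bigl[V(R_k)-V(R_{k+1})-DV(R_{k+1})\eta_k\bigr]
+\sum_{l>k}(D_l-\bE D_l)\eta_k
+\bigl(\bE\,DV(R_{k+1})-\bar D\bigr)\eta_k .
\]
The first bracket and each $D_l$ have $\|\cdot\|_*\le Ca_2$. So the first bracket contributes at most $Ca_2\rho(k)$ to $|e_k|$. In the $l$th term of the sum we may decouple either $f^j$ or all the variables with $|i-j|\le k$, and in both cases the decoupled expectation is zero. That term therefore contributes at most $Ca_2\min\{\rho(k),\rho(l-k)\}$. The last term contributes at most $Ca_2(k+1)\rho(k)$. Altogether,
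\[
|e_k|\le Ca_2\Bigl((k+1)\rho(k)+\sum_{i>k}\rho(i)\Bigr).
\]
Use this bound for $k+1\le\sqrt n$ and the first one otherwise. The result is $\sum_k|e_k|\le CB_n(a_2+a_1/\sqrt n)$. Summing over $j$ and using \eqref{eq:var} proves \eqref{eq:steinest}.
\end{proof}

Applied to a smooth cutoff, the proposition gives, for all $R\ge1$ and $\kappa>0$,
\begin{equation}\label{eq:tail}
\bP(|S_N|>R\sqrt N)\le C\omega+C_\kappa R^{-\kappa}.
\end{equation}

\subsection{Large scales}

\begin{prop}\label{prop:large}
Let $1\le L\le\sqrt N$, and let $h$ be smooth with $\|D^jh\|_\infty\le L^{-j}$ for $0\le j\le6$. Then
\[
|\nu_N(h)|\le C\omega\max_{j=2,3}N^{j/2}\|D^j(h*\Phi_{N/14})\|_\infty+C\omega^2N^3L^{-6}+CN^{-1}.
\]
In particular, $|\nu_N(p_L*1_U)|\le C\omega$ if $\frac12\sqrt N\omega^{1/6}\le L\le\sqrt N\omega^{1/6}$.
\end{prop}

\begin{proof}
Let $g=\lceil N\omega^{2/3}\rceil$, so that $\rho(g)\le C/N$ by \eqref{eq:rho}. Choose six intervals of length $g$ in $[0,N)$ whose complement consists of seven intervals of length at least $N/14$. Let $\eta_1,\dots,\eta_6$ be the sums over the six short intervals. The expression
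\begin{equation}\label{eq:alt}
\sum_{J\subset\{1,\dots,6\}}(-1)^{|J|}h\Bigl(S_N-\sum_{j\in J}\eta_j\Bigr)
\end{equation}
is a value of $\Delta_{\eta_1}\cdots\Delta_{\eta_6}h$, so its modulus is at most $C\prod_j\min\{1,|\eta_j|/L\}$. By decoupling and \eqref{eq:var}, its expectation is $O(g^3L^{-6}+\rho(g))=O(\omega^2N^3L^{-6}+N^{-1})$. The same holds if the $f^i$ are replaced by independent $\cN(0,\Sigma)$ vectors.

Subtract the two expectations. The term $J=\emptyset$ gives $\nu_N(h)$. By decoupling, any other term gives
\[
\pm\bigl(\mu_{n_0}*\dots*\mu_{n_{|J|}}-\Phi_{n_0}*\dots*\Phi_{n_{|J|}}\bigr)(h)+O(\rho(g)),
\]
with at least two factors and all $n_i\in[N/14,N]$. Note that $\omega_{n_i}\le C\omega$. Expand the convolution using $\mu_{n_i}=\Phi_{n_i}+\nu_{n_i}$. A term with exactly one factor $\nu_{n_i}$ also contains a Gaussian factor, and Proposition~\ref{prop:smooth} bounds it by the first term in the statement. A term with at least two such factors is $O(\omega^2N^3L^{-6})$, by two applications of Proposition~\ref{prop:smooth}.

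For the last assertion, take $h$ to be a constant multiple of $p_L*1_U$, and use $\|D^j(h*\Phi_{N/14})\|_\infty\le CN^{-j/2}\|h\|_\infty$.
\end{proof}

\subsection{Small scales}
The next estimate says that a function oscillating at scale $\ell$ has small expectation. It is important that the function may depend on further variables.

\begin{prop}\label{prop:small}
Let $I$ be an interval with $N/2\le|I|\le N$, and let $z$ be a finite family of variables $f^j$ with $j\notin I$. Let $F(y,z)$ be measurable, with $\|F(y,\cdot)\|_*\le1$ for all $y\in\bR^d$. If $B\le\ell\le\sqrt N$ and $\kappa>0$, then, with convolution in $y$,
\[
|\bE(\psi_\ell*F)(S_I,z)|\le C_\kappa\bigl[(B/\ell)^{5/2}+(\ell/\sqrt N)^\kappa\bigr].
\]
\end{prop}

\begin{proof}
Let $M\ge4\max\{\kappa,8\}$ be a multiple of four, and put
\[
\lambda=\min\{(\ell/B)^{1/3},\sqrt N/\ell\},\qquad m=\lceil\ell^2\lambda\rceil,\qquad g=\lceil\ell^2/\lambda\rceil .
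\]
By \eqref{eq:rho}, $\rho(g)\le CB\ell^{-3}\lambda^{3/2}\le C(B/\ell)^{5/2}$. It therefore suffices to prove the bound $C(\lambda^{-M/4}+\rho(g))$, where constants may now depend on $M$. We may assume $\lambda\ge16M$. Then $M(m+3g)\le N/2$, so $I$ contains $M$ intervals of length $m+2g$ at mutual distances at least $g$. Divide each of them into a core of length $m$ and two flanks of length $g$. Let $\eta_j$ be the sum over the two flanks of the $j$th interval.

The function $\Psi=\psi_\ell*F$ satisfies $\Psi=\tilde\psi_\ell*\Psi$. This property is preserved by differences and convolutions in $y$. Any bounded function $\Psi$ having it obeys
\begin{equation}\label{eq:two}
\|\Delta_v\Psi\|_\infty\le C\min\{1,|v|/\ell\}\|\Psi\|_\infty,\qquad
\Bigl\|\int\Psi(\cdot+v)\,\mu_m(dv)\Bigr\|_\infty\le C\lambda^{-1/2}\|\Psi\|_\infty .
\end{equation}
The first bound follows from $\|D^j\Psi\|_\infty\le C_j\ell^{-j}\|\Psi\|_\infty$. For the second, write $\mu_m=\Phi_m+\nu_m$. The Gaussian part gives the factor $C\ell/\sqrt m\le C\lambda^{-1/2}$, by \eqref{eq:psi}. By Proposition~\ref{prop:smooth}, the other part gives $C(B/\sqrt m)(\sqrt m/\ell)^3\le CB\lambda/\ell\le C\lambda^{-2}$.

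With $S'=S_I-\sum_j\eta_j$, expand
\[
\Psi(S_I,z)=\sum_{J\subset\{1,\dots,M\}}\Bigl(\prod_{j\in J}\Delta_{\eta_j}\Psi\Bigr)(S',z).
\]
Each term has $\|\cdot\|_*\le C$. If $|J|\ge M/2$, the term is at most $C\prod_{j\in J}\min\{1,|\eta_j|/\ell\}$ in modulus. By decoupling, its expectation is $O((\sqrt g/\ell)^{M/2}+\rho(g))=O(\lambda^{-M/4}+\rho(g))$.

Suppose $|J|<M/2$. For $j\notin J$, the term does not involve the flanks of the $j$th interval, so the $j$th core can be decoupled. Doing so for all $j\notin J$ costs $C\rho(g)$. Integrating out these cores applies the second operator in \eqref{eq:two} more than $M/2$ times, and leaves a function bounded by $C\lambda^{-M/4}$.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}
We keep the setting of Section~\ref{sec:prelim} and argue by induction on $N$. Put
\[
q=\max\Bigl\{1,\max_{1\le n<N}\delta_n/\omega_n\Bigr\}.
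\]
No constant $C$ below depends on $q$. For $1\le n<N$, \eqref{eq:shell} gives $\mu_n(U^t\setminus U^{-t})\le C(t+qB)/\sqrt n$. This holds for all translates of $U$, so
\begin{equation}\label{eq:ind}
\sup_y\bE u_r(y+S_n)\le Cqr/\sqrt n,\qquad r\ge B,\quad1\le n<N .
\end{equation}

We now introduce the average along the orbit. Let $K=\lfloor N/2\rfloor$ and $I=[K,N)$, and let $z$ consist of the $f^i$ with $i\in[0,K)\cup[N,N+K)$. For $0\le j<K$,
\[
Y_j:=S_N\circ T^j=S_I+Z_j(z),\qquad Z_j(z)=S_{[j,K)}+S_{[N,N+j)} .
\]
Given a function $h$ on $\bR^d$, define
\[
\bar h(y,z)=\frac1K\sum_{j=0}^{K-1}h(y+Z_j(z)).
\]
By invariance,
\begin{equation}\label{eq:slide}
\mu_N(h)=\bE\,\bar h(S_I,z).
\end{equation}
The first two inequalities in \eqref{eq:u} pass to $\bar u_r$, and the first holds also for the derivative in any one variable of $z$. Finally, let $\chi(x)=\min\{1,\max\{0,x-1\}\}$.

The key step is a tail bound, with exponent greater than one, for the time that $(Y_j)$ spends near $\partial U$.

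\begin{lem}\label{lem:occ}
If $U$ is convex, $s\ge1$ and $0<\ell\le Bs^{4/9}$, then
\[
\bP\bigl(\bar u_\ell(S_I,z)>s\omega\bigr)\le Cqs^{-11/10}.
\]
\end{lem}

\begin{proof}
Since $\bar u_\ell\le1$, we may assume $s\omega<1$. By monotonicity we may replace $\ell$ by $r=Bs^{4/9}$. Put $R=s^{1/(180d)}$ and $\kappa=360d$, so that $R^{-\kappa}=s^{-2}$. As $rR\le Bs\le\sqrt N$, there is $L=2^ir$, $i\ge0$, with $\sqrt N/(2R)<L\le\sqrt N/R$.

\emph{Step 1: adding independent noise.}
Let $\tau=s\omega/(2(1+a_0)^2)$ and $F=\chi(\bar u_r/\tau)$. By \eqref{eq:u}, $\|F(y,\cdot)\|_*\le C$. Moreover, if $\bar u_r(y,z)>s\omega$, then $F(y-x,z)=1$ for $|x|\le a_0r$. Therefore
\[
\bP(\bar u_r(S_I,z)>s\omega)\le\tfrac43\,\bE(\phi_r*F)(S_I,z).
\]
By \eqref{eq:LP},
\[
\phi_r*F=p_L*\phi_r*F+\sum_{r\le\ell'<L}\psi_{\ell'}*(\phi_r*F).
\]
By Proposition~\ref{prop:small}, the sum has expectation $O((B/r)^{5/2}+R^{-\kappa})=O(s^{-10/9})$.

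Since $r\le L$, we have $|p_L*\phi_r(x)|\le CL^{-d}(1+|x|/L)^{-\kappa-d}$. Let $\zeta$ be an independent random vector with density proportional to the right side. Then
\[
\bE(p_L*\phi_r*F)(S_I,z)\le C\,\bP\Bigl(\frac1K\sum_{j<K}u_r(Y_j+\zeta)>\tau\Bigr).
\]
We have $\bP(|\zeta|>\sqrt N)\le CR^{-\kappa}=Cs^{-2}$. On the complementary event, the average is at most $\Lambda_1+\Lambda_2$, where
\[
\Lambda_1=\frac1K\sum_{j<K}u_r(Y_j+\zeta)1_{\{|Y_j|>R\sqrt N\}},\qquad
\Lambda_2=\frac1K\sum_{j<K}u_r(Y_j+\zeta)1_{\{|Y_j+\zeta|\le2R\sqrt N\}} .
\]

\emph{Step 2: the first moment of $\Lambda_1$.}
Summing the last bound in \eqref{eq:u} over dyadic annuli gives $\bE u_r(y+\zeta)\le Cr/L$ for all $y$. By \eqref{eq:tail} and $\omega<1/s$,
\[
\bE\Lambda_1\le C(r/L)(\omega+R^{-\kappa})\le CR\,\omega s^{4/9-1}.
\]
Hence $\bP(\Lambda_1>\tau/2)\le CRs^{-14/9}\le Cs^{-3/2}$.

\emph{Step 3: the second moment of $\Lambda_2$.}
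Let $j<l<K$ and $n=l-j$. Then $Y_l-Y_j=S_{[N+j,N+l)}-S_{[j,l)}$, and the two intervals are at distance at least $K$. Decoupling, \eqref{eq:ind} and \eqref{eq:rho} give
\[
\sup_y\bE u_r(y+Y_l-Y_j)\le Cqr/\sqrt n+C\rho(K)\le Cqr/\sqrt n .
\]
For $j=l$ we use $u_r\le1$. The density of $\zeta$ is at most $CL^{-d}$. Integrating first in $\zeta$, with the substitution $y=Y_j+\zeta$, we get
\begin{align*}
\bE\Lambda_2^2&\le\frac{CL^{-d}}{K^2}\sum_{j\le l<K}\int_{|y|\le2R\sqrt N}u_r(y)\,\bE u_r(y+Y_l-Y_j)\,dy\\
&\le CL^{-d}\cdot r(R\sqrt N)^{d-1}\cdot\frac{qr}{\sqrt N}
\le CqR^{2d-1}s^{8/9}\omega^2 .
\end{align*}
Since $R^{2d-1}\le s^{1/90}$, we obtain $\bP(\Lambda_2>\tau/2)\le Cqs^{1/90-10/9}=Cqs^{-11/10}$.
\end{proof}

\begin{lem}\label{lem:local}
If $U$ is convex and $B\le\ell\le\sqrt N\omega^{1/6}$, then
\[
|\mu_N(\psi_\ell*1_U)|\le Cq\,\omega\,(B/\ell)^{1/5}.
\]
\end{lem}

\begin{proof}
Let $h=\tilde\psi_\ell*1_U$. Since $\psi_\ell*1_U=\psi_\ell*h$, \eqref{eq:slide} gives
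\[
\mu_N(\psi_\ell*1_U)=\bE(\psi_\ell*\bar h)(S_I,z).
\]
By \eqref{eq:psi}, the function $\bar h$ and its derivative in each variable are bounded by $C\bar u_\ell$. Put $s=(\ell/B)^{9/4}$ and $\tau=s\omega$, and let
\[
F=\bar h\cdot\bigl(1-\chi(\bar u_\ell/\tau)\bigr).
\]
This function vanishes where $\bar u_\ell\ge2\tau$. By the product rule and \eqref{eq:u}, $\|F(y,\cdot)\|_*\le C\tau$. We apply Proposition~\ref{prop:small} with $\kappa=15$. Since $(\ell/\sqrt N)^{15}\le\omega^{5/2}\le(B/\ell)^{5/2}$, it gives
\[
|\bE(\psi_\ell*F)(S_I,z)|\le C\tau(B/\ell)^{5/2}=C\omega(B/\ell)^{1/4}.
\]

The remainder satisfies $|\bar h-F|\le C\bar u_\ell1_{\{\bar u_\ell>\tau\}}$. A shift of the argument $y$ amounts to a translation of $U$. Lemma~\ref{lem:occ} therefore gives, uniformly in $x$,
\[
\bE|\bar h-F|(S_I-x,z)\le Cq\omega\Bigl(s\cdot s^{-11/10}+\int_s^\infty t^{-11/10}\,dt\Bigr)\le Cq\omega(B/\ell)^{9/40}.
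\]
Integration against $|\psi_\ell(x)|\,dx$ completes the proof.
\end{proof}

To finish the proof of the theorem, let $\Lambda\ge1$ and $\ell_1=\Lambda B$. If $\omega\le\Lambda^{-6/5}$, there is $L=2^i\ell_1$, $i\ge0$, with $\frac12\sqrt N\omega^{1/6}<L\le\sqrt N\omega^{1/6}$. Lemma~\ref{lem:smoothing}, Proposition~\ref{prop:large} and Lemma~\ref{lem:local} then yield
\[
\delta_N\le C\omega\bigl(\Lambda+q\Lambda^{-1/5}\bigr),
\]
with $C$ independent of $\Lambda$. Fix $\Lambda$ so that $C\Lambda^{-1/5}\le\frac12$. If $\omega$ is not small enough for the preceding arguments, use $\delta_N\le1$. In all cases $\delta_N/\omega_N\le C_1+q/2$, for a constant $C_1\ge1$ independent of $N$. By induction, $\delta_N/\omega_N\le2C_1$ for every $N$. \qed

\subsection{Proof of Theorem~\ref{thm:1d}}
The cutoff $\chi(\bar u/\tau)$ is not a product of a function of the past and a function of the future, so (B1) does not apply to it. We replace it by polynomial majorants, and replace the induction on $N$ by an induction on the scale.

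Put $\rho(0)=C_0$ and $\rho(n)=C_0n^{-200}$ for $n\ge1$. Then $B_n\le C$ and $\omega\asymp N^{-1/2}$, and we may assume that $N$ is large. A \emph{wave} is a random variable $H=\exp(\ii\sum_jt_jf^j)$ with finitely many nonzero \emph{frequencies} $t_j$. We write $[H]=1+\max_j|t_j|$.

By (B1), Lemma~\ref{lem:dec} holds for a wave $H$, with $[H]$ in place of $\|F\|_*$. It also holds for $H\cdot G(f^{j_1},\dots,f^{j_k})$, with $G$ smooth and $k\le72$, if $\|F\|_*$ is replaced by $C[H]\|G\|_{C^{k+2}}$. To see this, cut $G$ off outside a fixed cube containing the range of its arguments, and apply Fourier inversion. In particular \eqref{eq:var} holds.

Moreover, for ordered products of at most $72$ factors $f^j$, the covariance across a gap of length $n$ is $O(n^{-200})$. A decay $O(n^{-k/2})$ of these covariances, for up to $k$ factors, implies $|\bE S_n^k|\le Cn^{k/2}$ \cite[Theorem~1]{DL}. Thus
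\begin{equation}\label{eq:72}
\bE S_n^{72}\le Cn^{36}.
\end{equation}

\begin{lem}\label{lem:waves}
Let $e_t(y)=e^{\ii ty}$.
\begin{itemize}
\item[(i)] For $|t|\le1$, we have $|\nu_n(e_t)|\le C(\sqrt n\,t^2+n|t|^3)$.
\item[(ii)] For $N^{-1/2}\le|t|\le1$ and $s=|t|\sqrt N$, we have
\[
|\nu_N(e_t)|\le CN^{-1/2}s^3e^{-cs^2}+CN^{-1}s^6 .
\]
\item[(iii)] If the frequencies of a wave $H$ equal $t$ on an interval of length $n$, then
\[
|\bE H|\le C[H]\,|t|^{200}+C(1+nt^2)^{-100}.
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) Repeat the proof of \eqref{eq:steinest} with $V=e_t$, $a_1=|t|$ and $a_2=t^2$. Each function decoupled there is a combination of terms $a_iHG$. Here $H$ is a wave with $[H]\le2$, and $G$ is a smooth function of at most five variables whose derivatives are bounded uniformly in $t$. So \eqref{eq:steinest} holds. For $\varphi(t)=\mu_n(e_t)$ it reads
\[
|\varphi'(t)+n\sigma^2t\varphi(t)|\le C(\sqrt n\,|t|+nt^2).
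\]
Integrating this differential inequality gives (i).

For (ii) and (iii), note that $\Delta_\eta$ acts on $e_t$ as multiplication by $e^{\ii t\eta}-1$. Suppose that $\eta_1,\dots,\eta_{2k}$ are each a sum over one or two intervals of length $g$, and that they are supported in $2k$ intervals at mutual distances at least $g$. Then, for $|t|\le1$,
\begin{equation}\label{eq:prod}
\bE\prod_{j=1}^{2k}|e^{\ii t\eta_j}-1|
\le\frac12\bE\prod_{j\le k}|e^{\ii t\eta_j}-1|^2+\frac12\bE\prod_{j>k}|e^{\ii t\eta_j}-1|^2
\le C_k\bigl((gt^2)^k+\rho(g)\bigr),
\end{equation}
because the products of squares are linear combinations of waves and can be decoupled.

(ii) Repeat the proof of Proposition~\ref{prop:large} with $h=e_t$ and $L=1/|t|$. Use \eqref{eq:prod} to bound \eqref{eq:alt}, and (i) in place of Proposition~\ref{prop:smooth}. The remaining functions to be decoupled are waves.

(iii) We may assume $t\ne0$. Put $\ell=1/|t|$, $\lambda=\min\{\ell^{1/3},\sqrt n/\ell\}$ and $M=2400$. The claim is trivial if $\lambda<16M$. Otherwise define $m$, $g$, the cores and the flanks inside the given interval as in Proposition~\ref{prop:small}. Expand each factor $e^{\ii t\eta_j}$ of $H$ as $1+(e^{\ii t\eta_j}-1)$. Terms with $|J|\ge M/2$ have expectation $O(\lambda^{-M/4}+\rho(g))$, by \eqref{eq:prod}.

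In the other terms, more than $M/2$ cores can be decoupled, at the cost $C[H]\rho(g)$. By (i), each of them contributes a factor
\[
|\mu_m(e_t)|\le e^{-\sigma^2\lambda/2}+C\lambda/\ell\le C\lambda^{-1/2}.
\]
Thus $|\bE H|\le C(\lambda^{-600}+[H]\rho(g))$. Since $g\ge\ell$, this proves (iii).
\end{proof}

From now on $\ell$ is a power of two. Call a wave $H$ \emph{$\ell$-admissible} if $[H]\le\ell$ and its frequencies vanish outside $[0,2\ell^2)\cup[N,N+2\ell^2)$. Define
\[
b(\ell)=\sup\bigl\{|\bE[H\psi((S_N-x)/\ell)]|:x\in\bR,\ H\text{ is $\ell$-admissible}\bigr\}.
\]

\begin{lem}\label{lem:b}
There are constants $\ell_1$ and $C_1$, with $\ell_1$ a power of two, such that
\[
b(\ell)\le C_1\bigl(\ell^{-4}N^{-1/2}+(\ell/\sqrt N)^{200}\bigr),\qquad\ell_1\le\ell\le\sqrt N/2 .
\]
\end{lem}

\begin{proof}
Fourier inversion of $\psi$ and Lemma~\ref{lem:waves}(iii), applied on $[2\ell^2,N)$, give
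\[
b(\ell)\le C\bigl(\ell^{-199}+(\ell/\sqrt N)^{200}\bigr).
\]
This proves the claim when $\ell^{195}\ge\sqrt N$, for a suitable $C_1\ge1$. We continue by downward induction on $\ell$. Assume that $\ell\ge2$, that $\ell^{195}<\sqrt N$, and that the claim holds at all larger scales. The constants $C$ below do not depend on $C_1$ or $\ell_1$. Set
\[
R=\ell^{33},\qquad m=R^2,\qquad\ve=\ell^{-40},\qquad w_L(y)=(1+|y|/L)^{-2}.
\]

\emph{Step 1: a consequence of the induction hypothesis.}
Let $Q\ge0$ be an integral of $R$-admissible waves against a complex measure of total variation at most $\|Q\|$. We claim that, for powers of two $L\in[R,m]$,
\begin{equation}\label{eq:weighted}
\bE[Q\,w_L(S_N-x)]\le CLN^{-1/2}\bigl(\ell\,\bE Q+C_1\|Q\|R^{-5}\bigr).
\end{equation}
Indeed, $v=\phi_L*w_L$ satisfies $v\ge cw_L$ and $\|v\|_1=2L$. Let $L_0$ be the power of two in $(\sqrt N/(2\ell),\sqrt N/\ell]$, so that $L_0\ge m$. By \eqref{eq:LP},
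\[
v=p_{L_0}*v+\sum_{L\le\ell'<L_0}\psi_{\ell'}*v .
\]
The first term is bounded by $CL/L_0$. An $R$-admissible wave is also $\ell'$-admissible, so the remaining terms contribute at most
\[
2L\|Q\|\sum_{L\le\ell'<L_0}b(\ell')/\ell'\le CC_1L\|Q\|N^{-1/2}(R^{-5}+\ell^{-199}).
\]
As $\ell^{-199}\le R^{-5}$, this proves \eqref{eq:weighted}.

\emph{Step 2: averaging along the orbit.}
Fix an $\ell$-admissible wave $H$. In this proof let $Z_j=S_N\circ T^j-S_N=S_j\circ T^N-S_j$, and put
\[
D(y)=\frac1m\sum_{j=0}^{m-1}(H\circ T^j)\,\psi\Bigl(\frac{y+Z_j}\ell\Bigr).
\]
By invariance, $\bE[H\psi((S_N-x)/\ell)]=\bE D(S_N-x)$. Define
\[
Q_1=\frac1\ell\int|D(y)|^4\,dy,\qquad
Q_2=\frac1m\sum_{j=0}^{m-1}\theta\Bigl(\frac{Z_j}{R\ell}\Bigr),\qquad
\theta(x)=\Bigl(1-\frac{\sin x}x\Bigr)^{36}.
\]
We claim that
\begin{equation}\label{eq:major}
|D(y)|\le C(\ve+\ve^{-3}Q_1)\,w_{R\ell}(y)+CQ_2\,w_m(y).
\end{equation}
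Since $D=\tilde\psi_\ell*D$, H\"older's inequality gives $\|D\|_\infty^4\le CQ_1$. Together with $|D|\le\ve+\ve^{-3}|D|^4$, this proves \eqref{eq:major} for $|y|\le2R\ell$.

Let $|y|>2R\ell$. The indices $j$ with $|Z_j|\le|y|/2$ contribute at most $C(\ell/|y|)^2\le C\ve w_{R\ell}(y)$. The other indices have $|Z_j|>R\ell$, and they exist only if $|y|\le4\|f\|_\infty m$. Since $\theta(x)\ge c$ for $|x|\ge1$, they contribute at most $CQ_2w_m(y)$.

\emph{Step 3: estimates for $Q_1$ and $Q_2$.}
The Fourier transform of $\theta$ is a finite measure supported in $[-36,36]$. So $Q_2$ has the form required in Step~1, with $\|Q_2\|\le C$. Since $\theta(x)\le Cx^{72}$, \eqref{eq:72} gives $\bE Q_2\le C\ell^{-72}$.

By Fourier inversion,
\[
Q_1=\frac1{(2\pi)^3m^4}\sum_{j_1,\dots,j_4<m}\ \int_{s_1+\dots+s_4=0}\ \prod_{k=1}^4\hat\psi(s_k)\,(H_k\circ T^{j_k})\,e^{\ii s_kZ_{j_k}/\ell}\,ds_1\,ds_2\,ds_3,
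\]
where two of the $H_k$ equal $H$ and two equal its complex conjugate. Apart from the factors $\hat\psi(s_k)$, the integrand is an $R$-admissible wave $H'$ with $[H']\le C\ell$. So $Q_1$ also has the form required in Step~1, with $\|Q_1\|\le C$.

To estimate $\bE Q_1$, relabel so that $j_1\le\dots\le j_4$. For $k=1,2,3$ put $n_k=j_{k+1}-j_k$ and $v_k=s_1+\dots+s_k$. Then $|v_k|\le4$ and $|v_1|,|v_3|\ge\frac12$. On $[j_k+2\ell^2,j_{k+1})$ the frequencies of $H'$ equal $v_k/\ell$. Apply Lemma~\ref{lem:waves}(iii) to the most favorable of these three intervals. Since $|v_k|\le4$, the loss of $2\ell^2$ sites affects only the constant, and we get
\[
|\bE H'|\le C\ell^{-199}+C\prod_{k=1}^3(1+n_kv_k^2/\ell^2)^{-2}.
\]
Average over $n_k<m$ and integrate over $v_k$. The factors with $k=1$ and $k=3$ give $C\ell^2/m$ each. The factor with $k=2$ gives $Cm^{-1}\sum_{n<m}\min\{1,\ell/\sqrt n\}\le C\ell/\sqrt m$. Hence
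\[
\bE Q_1\le C\ell^{-199}+C(\ell/R)^5\le C\ve^4 .
\]

\emph{Step 4: conclusion.}
Apply \eqref{eq:weighted} to the two terms of \eqref{eq:major}. This gives
\[
\sqrt N\,b(\ell)\le CR\ell\bigl(\ell\ve+C_1\ve^{-3}R^{-5}\bigr)+Cm\bigl(\ell^{-71}+C_1R^{-5}\bigr)\le CC_1\ell^{-5}.
\]
The induction closes if $\ell_1$ is chosen larger than the last constant $C$.
\end{proof}

Now let $L$ be the power of two in $(\frac12N^{5/12},N^{5/12}]$, and let $U$ be an interval. The function $h=\tilde\psi_\ell*1_U$ has $\|h\|_1\le C\ell$ by \eqref{eq:psi}. So $|\mu_N(\psi_\ell*1_U)|=|\mu_N(\psi_\ell*h)|\le Cb(\ell)$, and Lemma~\ref{lem:b} gives
\[
\sum_{\ell_1\le\ell<L}|\mu_N(\psi_\ell*1_U)|\le CN^{-1/2}.
\]
By Fourier inversion and Lemma~\ref{lem:waves}(i),(ii),
\[
|\nu_N(p_L*1_U)|\le C\int_{|t|\le2/L}|\nu_N(e_t)|\,\frac{dt}{|t|}\le CN^{-1/2}.
\]
Here one first takes $U$ bounded and then passes to the limit. Since $(L/\sqrt N)^6\le N^{-1/2}$, Lemma~\ref{lem:smoothing} completes the proof. \qed

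\section{Verifying Assumption (A1)}\label{sec:applications}

\subsection{Dispersing billiards}
Let $T$ be the collision map of a planar dispersing billiard with finite horizon. Let the coordinates of $f$ be bounded and dynamically H\"older continuous on local stable and unstable manifolds, as in \cite[Section~7.3]{HLS}.

Theorem~2.4 of \cite{LS17} concerns bounded functions of finitely many collisions which are dynamically H\"older in each variable with a common constant. It bounds the error of decoupling across a gap of length $n$ by $C\theta^n$, $\theta<1$, times the sum of that constant and the supremum norm. For the functions in (A1) this sum is $O(\|F\|_*)$. So (A1) holds with an exponential rate, and $\delta_N=O(N^{-1/2})$ for every centered $f$ of this class with $\Sigma$ positive definite. For the same observables, \cite{HLS} gives $N^{-1/2}\log N$ for smooth test functions.

\subsection{Young towers}
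A functional correlation bound for Young towers is proved in \cite{FV}, with the sum of the H\"older constants in place of their maximum. Since we need the maximum, we include a proof.

\begin{prop}\label{prop:coded}
Let $T$ be the shift of a stationary sequence $(\xi_j)_{j\in\mathbb Z}$ with countably many states and $\beta(n)=O(n^{-\gamma})$, $\gamma>1$. Let $E$ be a set of states of positive probability, and let $\#[a,b]$ count the $j\in[a,b]$ with $\xi_j\in E$. Suppose $f$ is bounded and that, for some $\theta\in(0,1)$ and all $n\ge0$,
\[
|f(\xi)-f(\xi')|\le
\begin{cases}
C\theta^{\#[0,n]}&\text{if $\xi_j=\xi'_j$ for all $j\le n$},\\
C\theta^{\#[-n,0]}&\text{if $\xi_j=\xi'_j$ for all $j\ge-n$}.
\end{cases}
\]
Then \textup{(A1)} holds with $\rho(n)=O(n^{-\gamma})$.
\end{prop}

\begin{proof}
For bounded centered stationary variables with summable strong mixing coefficients, the $2k$th moment of a sum of $n$ terms is at most $Cn^k+Cn\sum_{j\le n}(j+1)^{2k-2}\alpha(j)$ \cite[Theorem~2.2]{Rio17}. Take an integer $k\ge\gamma$ and $c=\bP(\xi_0\in E)/2$. Markov's inequality gives $\bP(\#[1,n]<cn)\le Cn^{-\gamma}$. In particular, $\sum_n\bE\theta^{\#[-n,0]}<\infty$.

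Let $g=\lfloor(b-a)/3\rfloor$, which we may assume to be positive. For $j\le a$, replace $f^j$ by its conditional expectation given $(\xi_i)_{i\le a+g}$. This changes each of the two integrals in (A1) by at most $C\|F\|_*$ times
\[
\bE\min\Bigl\{1,\sum_{j\le a}\theta^{\#[j,a+g]}\Bigr\}
\le\bP(\#[1,g]<cg)+\theta^{cg}\sum_{n\ge0}\bE\theta^{\#[-n,0]}\le Cg^{-\gamma}.
\]
In the same way, for $j\ge b$, replace $f^j$ by its conditional expectation given $(\xi_i)_{i\ge b-g}$. The two resulting integrals differ by at most $2\|F\|_\infty\beta(g)$.
\end{proof}

Suppose that $T$ is modelled by a mixing Young tower, expanding or hyperbolic \cite{Y98,Y99}, whose return time has tail $O(n^{-\gamma-1})$. Uniform contraction is required only at returns to the base, as in \cite{FV}. Let $\xi_j$ be the element of the Markov partition visited at time $j$ in the natural extension, and let $E$ consist of the elements of the base. A H\"older observable then has the regularity required in Proposition~\ref{prop:coded}, by the contraction axioms.

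To bound $\beta(n)$, condition on the itinerary up to a visit to the base. By bounded distortion, the conditional law in the quotient tower has a density on the base with uniformly bounded H\"older norm. Such densities approach equilibrium in $L^1$ at the uniform rate $O(n^{-\gamma})$ \cite{Y99,KKM}. The probability of no visit during $n/2$ steps is also $O(n^{-\gamma})$. Hence $\beta(n)=O(n^{-\gamma})$.

Thus \eqref{eq:rates} holds for all centered H\"older observables with values in $\bR^d$ and $\Sigma$ positive definite. For $d=1$ and expanding towers, such rates are due to Gou\"ezel \cite{Gou05}.

\subsection{Proof of Proposition~\ref{prop:sharp}}
(i) Take a stationary renewal process whose increments have the law $\bP(\tau=n)=cn^{-\gamma-2}$, $n\ge1$, with mean $m$ and variance $v^2$. Let $f^j$ be the indicator of a renewal at time $j$, minus $1/m$. This is a Young tower as above, so (A1) holds, and $\Sigma=v^2/m^3>0$. As $S_N$ is supported on a lattice of span one, $\delta_N\ge cN^{-1/2}$. This settles the case $\gamma>2$.

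Let $\gamma\le2$. Write $\tau_0\ge0$ for the first renewal time, which has a finite mean, and $\Theta_k$ for the sum of the next $k$ increments. Then
\[
\bP(\tau_0+\Theta_k<N)=\bP(S_N>k-N/m).
\]
Dropping $\tau_0$ changes the left side by at most $\bE\tau_0\max_n\bP(\Theta_k=n)=O(k^{-1/2})$. For $km/2\le N\le2km$, the standard normal distribution function changes by $O(k^{-1/2})$ between the points $(N-km)/(v\sqrt{N/m})$ and $(N-km)/(v\sqrt k)$. Outside this range we use Chebyshev's inequality. Hence the Kolmogorov distance $d_k$ between $(\Theta_k-km)/(v\sqrt k)$ and $\cN(0,1)$ satisfies
\[
d_k\le\max_{km/2\le N\le2km}\delta_N+Ck^{-1/2}.
\]
On the other hand, with $\xi=(\tau-m)/(v\sqrt k)$, the inequality of Hall and Barbour \cite{HB} for independent summands gives
\[
C(d_k+k^{-1})\ge k\,\bE[\xi^21_{\{|\xi|>1\}}]+k\,\bigl|\bE[\xi^31_{\{|\xi|\le1\}}]\bigr| .
\]
The right side has order $k^{-(\gamma-1)/2}$ for $\gamma<2$, and $k^{-1/2}\log k$ for $\gamma=2$. In both cases this is the order of $\omega_k$, which dominates $k^{-1/2}$. The claim follows.

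\smallskip
(ii) Let $k=\psi/(4\|\psi\|_\infty)$, an even function with $k(0)>0$. For large $n$, put $\ell=n^{1/(4\gamma+2)}$. Let $\bP_0$ be the uniform measure on $\{-1,1\}^n$, let $S$ be the sum of the coordinates, and let $\bP_1$ have density proportional to $1+k(S/\ell)$ with respect to $\bP_0$. Averaging over $g$ coordinates replaces $k(y/\ell)$ by
\[
\frac1{2\pi}\int\hat k(t)\cos^g(t/\ell)\,e^{\ii ty/\ell}\,dt=O\bigl(e^{-cg/\ell^2}(1+|y|/\ell)^{-2}\bigr).
\]
The estimate follows from two integrations by parts, as $\frac12\le|t|\le2$ on the support of $\hat k$. In particular, the normalizing constant is $1+O(e^{-cn/\ell^2})$.

It follows that, under $\bP_1$, the law of the coordinates outside any set of $g$ sites is within total variation distance
\[
C\ell n^{-1/2}e^{-cg/\ell^2}=C\ell^{-2\gamma}e^{-cg/\ell^2}\le C(1+g)^{-\gamma}
\]
of the uniform law. For $g\le n/2$ this uses that the sum of the other coordinates has $\bP_0$-atoms of size $O(n^{-1/2})$. For $g>n/2$ it follows by decreasing $c$. Thus $\beta(g)\le Cg^{-\gamma}$, uniformly in $n$. The coordinates are centered by symmetry, and their covariances are $O(e^{-cn/\ell^2})$.

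Since $k(0)>0$, for a small fixed $a>0$ we have
\[
\bP_1(|S|\le a\ell)-\bP_0(|S|\le a\ell)\ge c\,\ell n^{-1/2}=c\,n^{-\gamma/(2\gamma+1)}.
\]
Under $\bP_0$, the law of $S/\sqrt n$ is within $Cn^{-1/2}$ of $\cN(0,1)$. So under $\bP_1$ its Kolmogorov distance from $\cN(0,1)$ is at least $c\,n^{-\gamma/(2\gamma+1)}$.

Finally, concatenate independent strings of this kind, with lengths $n_j$ and scales $\ell_j$ such that $n_1+\dots+n_{j-1}=o(\ell_j)$. The bound on $\beta$ persists, and $\operatorname{Var}S_N=N+O(1)$. At time $N=n_1+\dots+n_j$, the earlier strings move the sum by $o(\ell_j)$, which does not affect the order of the lower bound. \qed

\end{document}
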